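\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}

\title[Simple closed curves and energy functions]
{Simple closed curves, energy functions, and the $p$-curvature conjecture on generic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simple closed curves detect whether a semisimple surface group representation
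of rank two has finite image, but they can fail to do so in higher rank. We
show that this failure disappears in large genus. Consider a semisimple
representation of rank $r$ on a surface of genus $g\ge5r^2$ with any number of
punctures. If its traces along nonseparating simple closed curves are bounded,
then it is unitary. If they take finitely many values, then its image is
finite. As a consequence, the Grothendieck--Katz $p$-curvature conjecture holds
for connections of rank $r$ on generic curves of genus $g\ge5r^2$. The proofs
rest on a finite system of simple closed curves that controls the whole
representation, and on a maximum principle for energy functions on
Teichm\"uller space.
\end{abstract}

\maketitle

\section{Introduction}

A linear representation of a surface group is easiest to observe along simple
closed curves. These are the curves that can be pinched, so their monodromy
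becomes visible when a Riemann surface degenerates. Kisin and McMullen asked
whether a representation under which every simple closed curve has finite order
must have finite image. Koberda and Santharoubane used quantum representations
to show that the answer is negative in general \cite{KS}. Patel, Shankar and
Whang showed that it is positive for semisimple representations of rank two in
positive genus, and they deduced the Grothendieck--Katz $p$-curvature conjecture
in rank two on generic curves \cite{PSW}.

Our aim is to prove both statements in every rank, once the genus is large in
terms of the rank. To our knowledge, neither was known for any rank $r\ge3$ in
any genus $g\ge2$.

Our use of energy functions is related to an idea of Kim, Wan and Zhang \cite{KWZ}. They obtain global
information about an energy function on Teichm\"uller space by bounding it in
terms of the lengths of finitely many simple closed curves. They also control
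its dependence on the domain by freezing the map and varying the conformal
structure. Their targets are hyperbolic surfaces, for which any filling system
of curves suffices. For the symmetric space of $\GL_r(\C)$ we use a linear
condition: the images of the curves should span the algebra
generated by the representation.

Throughout, $\Sigma=\Sigma_{g,n}$ is an oriented surface of genus $g$ with
$n\ge0$ punctures, and $\Gamma=\pi_1(\Sigma)$. For
$\rho\colon\Gamma\to\GL_r(\C)$ we put
\[
 \Theta(\rho):=\{\tr\rho(\gamma):\gamma\text{ is an oriented nonseparating
 simple closed curve}\}.
\]
We call $\rho$ \emph{unitary} if it preserves a positive definite Hermitian form.

\medskip
\noindent\textbf{Bounded traces.}
The first result is proved by means of energy functions.

\begin{theorem}\label{thm:unitary}
Let $g\ge5r^2$, and let $\rho\colon\Gamma\to\GL_r(\C)$ be semisimple. If
$\Theta(\rho)$ is bounded, then $\rho$ is unitary.
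\end{theorem}

In this range, therefore, every non-unitary semisimple representation sends some
simple closed curve to a matrix of spectral radius greater than one. Also, every
compact subset of the character variety that is invariant under the mapping class
group consists of unitary characters. For rank two, bounded orbits were
classified by Biswas, Gupta, Mj and Whang \cite{BGMW}, and representations that
are elliptic on all simple closed curves were studied by Maret \cite{Maret}.

To prove Theorem~\ref{thm:unitary}, we find simple closed curves in a subsurface
of genus $r^2$ whose images span the algebra generated by $\rho$. They force the
energy on a complementary subsurface to be bounded along the mapping class group
orbit of $\rho$. The supremum of these energies is a plurisubharmonic function on
a moduli space of curves, and so it is constant. A second variation formula then
shows that the constant is zero.

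\medskip
\noindent\textbf{Finite monodromy.}
Landesman and Litt proved that a representation of rank $r<\sqrt{g+1}$ has finite
image if its conjugacy class has finite orbit under the mapping class group
\cite{LL}. Their hypothesis constrains the traces along the orbit of every closed
curve. We show that one orbit of curves is enough.

\begin{theorem}\label{thm:finite}
Let $g\ge5r^2$, and let $\rho\colon\Gamma\to\GL_r(\C)$ be semisimple. If
$\Theta(\rho)$ is finite, then $\rho$ has finite image.
\end{theorem}

The same spanning systems show that the orbit of $\rho$ is finite, and we then
apply the theorem of Landesman and Litt. This answers the question of Kisin and
McMullen in large genus. Let $J(r)$ be a Jordan constant, so that each finite
subgroup of $\GL_r(\C)$ has an abelian normal subgroup of index at most $J(r)$.

\begin{corollary}\label{cor:burnside}
Suppose that $\rho\colon\Gamma\to\GL_r(\C)$ sends every nonseparating simple
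closed curve to an element of finite order. If $g\ge5r^2$, then the
semisimplification of $\rho$ has finite image. If moreover $g\ge(r+1)J(r)^2$, then
$\rho$ itself has finite image.
\end{corollary}

\medskip
\noindent\textbf{The $p$-curvature conjecture.}
The conjecture of Grothendieck and Katz predicts that an algebraic connection
whose $p$-curvatures vanish for almost all primes $p$ has finite monodromy. It is
known for Gauss--Manin connections \cite{Katz72}, for virtually solvable monodromy
\cite{CC,Bost,Andre}, and on certain locally symmetric varieties \cite{FK}. See
\cite{EG} for rigid connections and \cite{LamLitt} for a non-abelian analog.

Let $Y$ be the complement of $n$ points in a smooth projective curve of genus $g$
over a finitely generated subfield $K\subset\C$. We call $Y$ \emph{generic} if the
classifying map from $\operatorname{Spec}K$ to the moduli space $\mathcal M_{g,n}$
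over $\mathbb Q$ is dominant.

\begin{theorem}\label{thm:pcurv}
Let $Y$ be a generic curve of genus $g\ge5r^2$, and let $(V,\nabla)$ be an
algebraic vector bundle of rank $r$ with connection on $Y$. If its $p$-curvatures
vanish for almost all $p$, then its monodromy is finite.
\end{theorem}

The arithmetic input is Shankar's theorem that such a connection has finite
monodromy along every simple closed curve \cite{Shankar}. We do not treat generic
curves of genus less than $5r^2$, and we do not claim that this bound is optimal.
By \cite{KS}, some relation between genus and rank is necessary in
Corollary~\ref{cor:burnside}.

Several of our tools have earlier sources. Recovering a matrix from its traces
against a spanning set is Burnside's argument \cite{Burnside}. Moves on redundant
handles are used for finite quotients by Dunfield and Thurston \cite{DT}, and
ordered subproducts of generators are familiar from computational group theory
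\cite{BCFLS}. For closed surfaces, plurisubharmonicity of the energy is due to
Toledo \cite{Toledo}, and To\v si\'c described the kernel of its Levi form
\cite{Tosic}. We need these facts in the presence of a puncture, and we prove them
in that setting. Proposition~\ref{prop:nomax} is modeled on the rank bounds for
isomonodromic deformations in \cite{LLiso}; see also \cite{MT}.

\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{sec:prelim} collects the facts on markings and harmonic metrics that
we use. Section~\ref{sec:span} constructs the spanning systems.
Section~\ref{sec:variation} treats the second variation of the energy.
Theorem~\ref{thm:unitary} is proved in Section~\ref{sec:bounded}, and the remaining
results in Section~\ref{sec:finite}.

\section{Surface groups and energy functions}\label{sec:prelim}

\subsection{Markings and elementary moves}

A \emph{marking} of $\Sigma$ is a generating system
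$(a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n)$ of $\Gamma$ obtained from the standard one
by an orientation-preserving homeomorphism fixing the base point and each puncture.
We call $T_i=(a_i,b_i)$ the $i$-th \emph{handle}, and write
\[
 \beta_i:=a_ib_ia_i^{-1},\qquad \kappa_i:=[a_i,b_i]=\beta_ib_i^{-1}.
\]
The defining relation of $\Gamma$ is then
\begin{equation}\label{eq:relation}
 \beta_1\,b_1^{-1}\cdots\beta_g\,b_g^{-1}\,c_1\cdots c_n=1 .
\end{equation}

\begin{lemma}\label{lem:simple}
Take the product, in the given order, of some of the $2g+n$ factors in
\eqref{eq:relation}. If for some $i$ exactly one of $\beta_i$ and $b_i^{-1}$ is used,
then the product is represented by a nonseparating simple closed curve.
\end{lemma}

\begin{proof}
Cutting $\Sigma$ along disjoint curves representing $b_1,\dots,b_g$ gives a sphere
with $2g+n$ holes. The factors in \eqref{eq:relation} are its standard peripheral
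loops, formed with disjoint arcs from the base point to the holes. An ordered
subproduct is the boundary of a regular neighborhood of the corresponding holes and
arcs. Under the hypothesis, its class in the homology of the closed surface is
nonzero.
\end{proof}

We use the following \emph{moves}. Generators that are not mentioned stay fixed.
\begin{enumerate}
\item[(M1)] Replace $(a_i,b_i)$ by $(a_i,b_ia_i)$.
\item[(M2)] Replace $(T_i,T_{i+1})$ by $(\kappa_iT_{i+1}\kappa_i^{-1},T_i)$ or by
$(T_{i+1},\kappa_{i+1}^{-1}T_i\kappa_{i+1})$.
\item[(M3)] If $i<g$, put $z=\beta_{i+1}$. If $i=g$, put $z=c_1\cdots c_l$ for some
$1\le l\le n$. With $d=b_i^{-1}z$, replace $(a_i,b_i)$ by $(a_id^{-1},db_id^{-1})$.
In the first case replace $a_{i+1}$ by $da_{i+1}$, and in the second case replace
$c_j$ by $dc_jd^{-1}$ for $j\le l$.
\end{enumerate}
These substitutions are invertible, and they preserve the word \eqref{eq:relation}
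and the conjugacy class of each $c_j$. They are induced by a Dehn twist about $a_i$,
an exchange of two handles, and a Dehn twist about $d$. Hence they take markings to
markings; compare \cite[Chapter~8]{FM}.

We record three properties. First, (M1) replaces $\beta_i$ by $\beta_i':=a_ib_i$.
Since $a_i=\beta_i^{-1}\beta_i'$,
\begin{equation}\label{eq:betagen}
 \langle\beta_i,\beta_i'\rangle=\langle a_i,b_i\rangle .
\end{equation}
Second, (M2) lets us \emph{transport} a handle to the left or right. The transported
handle is conjugated by a word in the handles that it passes, and these are
unchanged. Third, after (M3) the old generators outside $T_i$ are words in the new
generators outside $T_i$ and the old element $b_i$. Indeed, in the first case
$da_{i+1}=b_i^{-1}a_{i+1}b_{i+1}$. In the second case the new product
$c_1\cdots c_l$ equals $b_i^{-1}zb_i$, which determines $z$ and hence $d$.

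\subsection{Harmonic metrics and energy functions}

Let $W$ be a compact oriented surface of genus $h\ge1$ with one boundary component.
We put the base point on the boundary, and denote the boundary loop by $\kappa$. Let
$\mathcal T$ be the Teichm\"uller space of once-punctured Riemann surfaces
$X=\overline X\setminus\{x_0\}$ marked by the interior of $W$. A representation
$\sigma\colon\pi_1(W)\to\GL_r(\C)$ is \emph{admissible} if $\sigma(\kappa)$ is
conjugate to a unitary matrix. Composition factors of admissible representations are
admissible.

Let $(V,D)$ be the flat bundle on $X$ with monodromy $\sigma$. A Hermitian metric $H$
on $V$ gives a decomposition $D=\nabla+\Psi$, where $\nabla$ is unitary and $\Psi$ is
self-adjoint. Write $\Psi=\theta+\theta^*$ with $\theta=\phi\,dz$. For an
$\End V$-valued form we use the conformally invariant norm
$\|P\,dz+R\,d\bar z\|^2=\int_X(|P|^2+|R|^2)\,dx\,dy$, where $|\cdot|$ is the
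Hilbert--Schmidt norm. Define
\[
 E_X(H):=\|\theta\|^2,\qquad E(X,\sigma):=\inf_HE_X(H).
\]
A metric is the same as an equivariant map to the nonpositively curved space
$\GL_r(\C)/\mathrm U(r)$, and $E_X(H)$ is a fixed multiple of its Dirichlet energy.

Let $X_\nu$ be the deformation of $X$ by a smooth compactly supported Beltrami
differential $\nu$. Expressing $\Psi$ in the coframe $dz+\nu\,d\bar z$ gives
\begin{equation}\label{eq:frozen}
 E_{X_\nu}(H)=\int_X
 \frac{(1+|\nu|^2)|\phi|^2-2\re(\nu\tr\phi^2)}{1-|\nu|^2}\,dx\,dy .
\end{equation}
For a Teichm\"uller deformation the same formula is the splitting into horizontal and
vertical energies used in \cite{KWZ}. It implies
\begin{equation}\label{eq:lipschitz}
 K_\nu^{-1}E(X,\sigma)\le E(X_\nu,\sigma)\le K_\nu E(X,\sigma),
 \qquad K_\nu:=\frac{1+\|\nu\|_\infty}{1-\|\nu\|_\infty}.
\end{equation}
Suitable finite-dimensional spaces of such $\nu$ give holomorphic charts on
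$\mathcal T$.

The metric $H$ is \emph{harmonic} if $\nabla_{\bar z}\phi=0$. Flatness of $D$ then
gives
\begin{equation}\label{eq:hitchin}
 [\nabla_z,\nabla_{\bar z}]=-[\phi,\phi^*].
\end{equation}
For a section $\xi$ of $\End V$ put
$D''\xi:=[\phi,\xi]\,dz+\nabla_{\bar z}\xi\,d\bar z$.

Near $x_0$ use a coordinate $e^{-\tau+i\vartheta}$. Let $\chi_T=\chi(\tau/T)$ be a
smooth cutoff with values in $[0,1]$, equal to $1$ outside $\{\tau\ge T\}$ and to $0$
on $\{\tau\ge2T\}$. If a function $\delta$ has finite Dirichlet integral near $x_0$,
then Hardy's inequality gives
\begin{equation}\label{eq:hardy}
 \int_{\tau\ge1}\frac{\delta^2}{\tau^2}\,d\tau\,d\vartheta<\infty,
 \qquad\text{and hence}\qquad
 \lim_{T\to\infty}\int_X\delta^2|d\chi_T|^2=0 .
\end{equation}

Any other metric has the form $H_s=H(e^s\cdot,e^s\cdot)$ with $s$ self-adjoint.
Taking the self-adjoint part of $e^sDe^{-s}-\nabla$ shows that the isometry $e^s$
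carries the field $\phi$ of $H_s$ to
\begin{equation}\label{eq:phis}
 \phi_s=\cosh(\ad s)\,\phi-\frac{\sinh(\ad s)}{\ad s}\,\nabla_zs .
\end{equation}
Set $w(x):=(e^{-2x}-1+2x)/(2x^2)$ for $x>0$ and $w(0):=1$. This function is positive,
continuous and decreasing.

\begin{lemma}\label{lem:convex}
Suppose that $H$ and $H_s$ have finite energy. Then $E_X(H_{\chi_Ts})\to E_X(H_s)$ as
$T\to\infty$. If $H$ is harmonic, then
\begin{equation}\label{eq:convex}
 E_X(H_s)\ge E_X(H)+\int_Xw(2|s|)\,|D''s|^2\,dx\,dy .
\end{equation}
\end{lemma}

\begin{proof}
At each point, $\lambda\mapsto H_{\lambda s}$, $0\le\lambda\le1$, is a geodesic of
length $|s|$. Thus $|s|$ has finite Dirichlet integral. By convexity of the distance,
the differential of $H_{\chi_Ts}$ has norm at most
$(1-\chi_T)|\Psi|+\chi_T|\Psi_s|+|s||d\chi_T|$, where $\Psi_s$ belongs to $H_s$. The
first assertion follows from \eqref{eq:hardy}.

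Diagonalize $s$ at a point. Then $\ad s$ multiplies each matrix entry by a real number
$x$ with $|x|\le2|s|$. Let $P$ and $R$ be the corresponding entries of $\phi$ and
$\nabla_zs$. We have
\begin{align*}
 \Bigl|P\cosh x-R\frac{\sinh x}{x}\Bigr|^2-|P|^2+2\re(P\overline R)
 &\ge\frac{2\sinh^2x-|\sinh2x-2x|}{2x^2}\bigl(|xP|^2+|R|^2\bigr)\\
 &=w(|x|)\bigl(|xP|^2+|R|^2\bigr).
\end{align*}
Sum over the entries, use $|\nabla_zs|=|\nabla_{\bar z}s|$, and integrate. If $s$ has
compact support, harmonicity gives $\int\langle\phi,\nabla_zs\rangle=0$, and
\eqref{eq:convex} follows. In general apply this to $\chi_Ts$ and use Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\sigma$ be admissible.
\begin{enumerate}
\item $E(X,\sigma)$ is finite. It is upper semicontinuous in $\sigma$ among
representations with the same value of $\sigma(\kappa)$.
\item $E(X,\sigma)=\sum_jE(X,\sigma_j)$, where the $\sigma_j$ are the composition
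factors of $\sigma$.
\item If $\sigma$ is irreducible, the infimum is attained by a harmonic metric.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By admissibility there are metrics that are flat near $x_0$, and they have finite
energy. By Lemma~\ref{lem:convex}, the infimum may be taken over them. Nearby
representations with the same boundary monodromy are realized by nearby flat
connections on the same smooth bundle, equal to $D$ near $x_0$. The energy of a fixed
metric of the above kind is continuous in the connection, so the infimum is upper
semicontinuous.

(2) A metric on $V$ induces metrics on the composition factors, whose forms $\Psi$ are
the diagonal blocks of the original one. Hence $\sum_jE(X,\sigma_j)\le E(X,\sigma)$.
Since $\sigma(\kappa)$ is diagonalizable, a composition series has a
$\sigma(\kappa)$-invariant splitting. Therefore $\bigoplus_j\sigma_j$ is a limit of
conjugates of $\sigma$ with the same boundary monodromy, and (1) gives the reverse
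inequality.

(3) The target is the product of $\mathbb R$ and $\mathrm{SL}_r(\C)/\mathrm{SU}(r)$.
The first factor is treated by Hodge theory on $\overline X$, since
$\det\sigma(\kappa)=1$. The action on the second factor has no fixed point at infinity.
For such an action, an equivariant map of finite energy on a complete manifold can be
replaced by a harmonic one of finite energy \cite{Corlette}; see also \cite{Simpson}.
The resulting metric is minimizing by \eqref{eq:convex}.
\end{proof}

\section{Spanning systems of simple closed curves}\label{sec:span}

Let $\rho\colon\Gamma\to\GL_r(\C)$ be any representation, and let $A$ be the linear
span of $\rho(\Gamma)$. It is an algebra of dimension at most $r^2$. Subalgebras are
assumed to contain the identity, so they contain the inverses of their invertible
elements. We say that a generator or a handle \emph{lies in} a subalgebra if its image
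under $\rho$ does, and we use the word \emph{generate} in the same way.

The next lemma removes one handle that escapes a given subalgebra, without decreasing
the algebra generated by what remains.

\begin{lemma}\label{lem:extract}
Suppose that $T_{m+1},\dots,T_g,c_1,\dots,c_n$ generate $A$, and that $g-m\ge2r^2-1$.
Let $C\subset A$ be a subalgebra. By moves that fix $T_1,\dots,T_m$, whose number is
bounded in terms of $g$, one can reach a marking such that
\begin{enumerate}
\item $T_{m+2},\dots,T_g,c_1,\dots,c_n$ generate $A$;
\item $\rho(\beta_{m+1})\notin C$, unless $C=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We disregard $T_1,\dots,T_m$ throughout the proof.

\smallskip\noindent
\emph{Step 1: spare handles.}
A strictly increasing chain of subalgebras of $A$ has at most $r^2$ members. So we can
select at most $r^2-1$ handles that generate $A$ together with the $c_j$. Call the other
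handles \emph{spare}. There are at least $r^2$ of them. Transport them to the left of
all the selected handles, which remain unchanged. Now (1) holds, and we are done if
$C=A$. From here on assume $C\ne A$.

\smallskip\noindent
\emph{Step 2: a redundant handle outside $C$.}
We shall reach a marking with a handle $T_i$ that has the following property:
\begin{itemize}
\item[$(*)$] $T_i$ does not lie in $C$, the handles before it lie in $C$, and the
generators outside $T_i$ generate $A$.
\end{itemize}
If some spare handle does not lie in $C$, then the first such handle satisfies $(*)$.

Suppose instead that all spare handles lie in $C$. By the bound on chains, one of them,
say $T$, lies in the algebra generated by the spare handles before it. There are two
cases.

If some selected handle does not lie in $C$, take the first one. By \eqref{eq:betagen},
after applying (M1) to it if necessary, its element $\beta$ does not lie in $C$. Call
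this element $z$, and transport $T$ to the position just before that handle.

If all handles lie in $C$, let $c_l$ be the first puncture generator outside $C$. Put
$z=c_1\cdots c_l$, and transport $T$ to the last position.

In both cases $\rho(z)\notin C$. Let $i$ be the new position of $T$, and let
$B\subset C$ be the algebra generated by the handles before it. The transport has
conjugated $T$ by a word in these handles, so $T_i$ lies in $B$. Now apply (M3) with
this $i$ and $z$. The new generator $a_iz^{-1}b_i$ does not lie in $C$. The new
generators outside $T_i$ generate an algebra that contains $B$, and hence contains the
old $\rho(b_i)$. By the third property of the moves, it contains all the selected
handles and all the old $\rho(c_j)$. So it equals $A$, and $(*)$ holds.

\smallskip\noindent
\emph{Step 3: moving the handle to the front.}
Transport $T_i$ to position $m+1$. It is conjugated by an element of $C$, so it still
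does not lie in $C$. The other generators are unchanged. After applying (M1) if
necessary, (2) holds by \eqref{eq:betagen}.
\end{proof}

Put $k:=r^2$. For $j=1,2,3$, the $j$-th \emph{block} of a marking consists of the
handles with indices $(j-1)k+1,\dots,jk$. Define
\[
 \mathcal P_j:=\bigl\{\beta_{(j-1)k+1}\,\beta_{(j-1)k+2}^{\epsilon_2}\cdots
 \beta_{jk}^{\epsilon_k}:\ \epsilon_2,\dots,\epsilon_k\in\{0,1\}\bigr\}.
\]
By Lemma~\ref{lem:simple}, these are nonseparating simple closed curves. We call the
marking \emph{spanning} if each of $\rho(\mathcal P_1)$, $\rho(\mathcal P_2)$,
$\rho(\mathcal P_3)$ spans the vector space $A$.

\begin{proposition}\label{prop:span}
If $g\ge5r^2$, then every marking can be changed into a spanning marking by a number of
moves bounded in terms of $g$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:extract} for $m=0,1,\dots,3k-1$ in turn. This is possible
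because $g-m>2r^2$, and because conclusion (1) supplies the hypothesis for the next
application. It remains to specify $C$.

For the first handle of a block take $C=A$. Suppose that $l$ handles of the block have
been fixed, where $1\le l<k$. Let $U_l$ be the span of the images of the products above
that involve only these handles, and take
\[
 C:=\{x\in A:U_lx\subset U_l\}.
\]
If $C=A$, then $U_l$ is a right ideal containing an invertible element, so $U_l=A$.
Otherwise the next element $\beta$ satisfies $U_{l+1}=U_l+U_l\rho(\beta)\ne U_l$. Hence
$\dim U_l\ge\min\{l,\dim A\}$ for all $l$, and $U_k=A$.
\end{proof}

\section{Variations of energy functions}\label{sec:variation}

In this section we show that the energy is plurisubharmonic on $\mathcal T$, and that it
has no positive local maximum when $h>r^2$.

\subsection{The second variation}

For a function $E$ defined near $0\in\C$, put
\[
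 \Delta_\varepsilon E:=\varepsilon^{-2}
 \Bigl(\frac14\sum_{j=0}^3E(i^j\varepsilon)-E(0)\Bigr).
\]
Let $\sigma$ be admissible and irreducible, and let $H$ be its harmonic metric on $X$
from Lemma~\ref{lem:energy}. Denote by $\mathscr W$ the space of sections
$\xi\in W^{1,2}_{\mathrm{loc}}(\End V)$ for which $\nabla\xi$ and $[\Psi,\xi]$ are square
integrable. For compactly supported $\xi$, integration by parts and \eqref{eq:hitchin}
give
\begin{equation}\label{eq:kahler}
 \|D''\xi^*\|^2=\int_X\bigl(|\nabla_z\xi|^2+|[\phi^*,\xi]|^2\bigr)\,dx\,dy
 =\|D''\xi\|^2 .
\end{equation}
Applying \eqref{eq:hardy} to $\delta=|\xi|$ extends this identity to all
$\xi\in\mathscr W$.

\begin{proposition}\label{prop:second}
Let $\nu_t=t\mu+t^2\mu_2+O(|t|^3)$ be a holomorphic curve in a finite-dimensional space
of smooth compactly supported Beltrami differentials, and put
$E(t):=E(X_{\nu_t},\sigma)$. Then there is $\xi\in\mathscr W$ such that
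\begin{equation}\label{eq:second}
 \liminf_{\varepsilon\to0}\Delta_\varepsilon E\ge2\|\eta+D''\xi\|^2,
 \qquad\text{where }\eta:=\mu\phi\,d\bar z .
\end{equation}
\end{proposition}

\begin{proof}
Write the harmonic metric for $X_{\nu_t}$ as $H_{s_t}$, scaled so that $\tr s_t$ vanishes
at a fixed point $x_*\in X$.

\smallskip\noindent
\emph{Step 1: $s_t\to0$ locally uniformly.}
The energies $E(t)$ tend to $E(0)$ by \eqref{eq:lipschitz}. The Bochner formula and the
mean value inequality therefore bound the differentials of the harmonic maps on compact
sets, uniformly in $t$. So each generator of $\pi_1(W)$ moves the value of $H_{s_t}$ at a
lift of $x_*$ by a bounded amount. Since there is no fixed point at infinity in
$\mathrm{SL}_r(\C)/\mathrm{SU}(r)$, these values stay in a compact set. Any subsequential
limit $H_s$ is harmonic and has energy at most $E(0)$. By \eqref{eq:convex}, $D''s=0$. As
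$s$ is self-adjoint, this means $Ds=0$. By irreducibility $s$ is a constant scalar, and so
$s=0$.

\smallskip\noindent
\emph{Step 2: expansion of the energy.}
Let $\Omega\subset X$ be the complement of a small disk about $x_0$, chosen so that
$\Omega$ contains the supports of the $\nu_t$. Put $N_t:=\|D''s_t\|_{L^2(\Omega)}$. By
\eqref{eq:phis} and Step~1,
\[
 \phi_{s_t}=\phi-\nabla_zs_t+o(1)\,|D''s_t|\qquad\text{on }\Omega .
\]
Insert this in \eqref{eq:frozen} to compute $E_{X_{\nu_t}}(H_{s_t})-E_X(H_{s_t})$, and
bound $E_X(H_{s_t})$ from below by \eqref{eq:convex}. Since
$\int\mu\tr(\phi\nabla_zs_t)=\langle\eta,D''s_t\rangle$, the result is
\begin{equation}\label{eq:lower}
\begin{aligned}
 E(t)\ge{}&E(0)-2\re\int_X\nu_t\tr\phi^2+2|t|^2\|\eta\|^2\\
 &+4\re\langle t\eta,D''s_t\rangle+N_t^2-o\bigl(|t|^2+N_t^2\bigr).
\end{aligned}
\end{equation}
On the other hand $E(t)\le E_{X_{\nu_t}}(H)$, and by \eqref{eq:frozen} this equals the
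right side of the first line of \eqref{eq:lower} up to $O(|t|^3)$. Hence
\begin{equation}\label{eq:apriori}
 \limsup_{t\to0}N_t/|t|\le4\|\eta\|,
\end{equation}
a bound that does not depend on $\Omega$.

\smallskip\noindent
\emph{Step 3: passage to the limit.}
Choose a sequence $\varepsilon\to0$ realizing the lower limit in \eqref{eq:second}. The
only flat sections of $\End V$ over $\Omega$ are scalars. By the Poincar\'e inequality and
\eqref{eq:apriori}, the sections $s_{i^j\varepsilon}/\varepsilon$ are therefore bounded in
$W^{1,2}_{\mathrm{loc}}$ after subtracting real constant scalars. Along a subsequence they
converge weakly to self-adjoint sections $\zeta_j$, and $\zeta_j\in\mathscr W$ by
\eqref{eq:apriori}. Note that $\sum_j\nu_{i^j\varepsilon}=O(\varepsilon^3)$. Average
\eqref{eq:lower} over $t=i^j\varepsilon$, use weak lower semicontinuity, and then let
$\Omega$ exhaust $X$. This gives
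\[
 \liminf_{\varepsilon\to0}\Delta_\varepsilon E\ge2\|\eta\|^2
 +4\re\langle\eta,D''\xi\rangle+\frac14\sum_{j=0}^3\|D''\zeta_j\|^2,
 \qquad \xi:=\frac14\sum_{j=0}^3i^{-j}\zeta_j .
\]
The sections $\xi$ and $\xi^*$ are two different Fourier coefficients of
$j\mapsto\zeta_j$. By Parseval's identity and \eqref{eq:kahler}, the last term of the
inequality is at least $\|D''\xi\|^2+\|D''\xi^*\|^2=2\|D''\xi\|^2$. This proves
\eqref{eq:second}.
\end{proof}

\begin{corollary}\label{cor:psh}
For every admissible $\sigma$, the function $E(\,\cdot\,,\sigma)$ is plurisubharmonic on
$\mathcal T$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:energy} we may assume that $\sigma$ is irreducible. The restriction to a
holomorphic disk is continuous by \eqref{eq:lipschitz}. By Proposition~\ref{prop:second},
a $C^2$ function touching it from above has nonnegative Laplacian at the point of contact.
Hence the restriction is subharmonic.
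\end{proof}

\subsection{Local maxima of the energy}

\begin{proposition}\label{prop:nomax}
Let $\sigma$ be admissible of rank $r$, and let $h>r^2$. If $E(\,\cdot\,,\sigma)$ has a
local maximum at $X$, then $E(X,\sigma)=0$.
\end{proposition}

\begin{proof}
Suppose that $E(X,\sigma)>0$. Along any curve $\nu_t=t\mu$, the sum of the quantities
$\Delta_\varepsilon E$ over the composition factors is nonpositive for small $\varepsilon$.
Each has nonnegative lower limit, so each lower limit is zero. We now replace $\sigma$ by a
composition factor with $\theta\ne0$. Proposition~\ref{prop:second} shows that for every
smooth compactly supported $\mu$ there is $\xi\in\mathscr W$ with
\begin{equation}\label{eq:exact}
 \nabla_{\bar z}\xi=-\mu\phi,\qquad[\phi,\xi]=0 .
\end{equation}

\smallskip\noindent
\emph{Step 1: meromorphic endomorphisms.}
Let $p\in X$, and let $z$ be a coordinate centered at $p$. Let $v$ be the vector field
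$z^{-1}\partial_z$ multiplied by a cutoff equal to $1$ near $p$. On $X\setminus\{p\}$ put
$\mu=\bar\partial v$. It vanishes near $p$, so it extends to a smooth compactly supported
Beltrami differential. With $\xi$ as in \eqref{eq:exact}, the section
\[
 \psi_p:=\theta(v)+\xi
\]
of $\End V$ commutes with $\theta$ and is holomorphic on $X\setminus\{p\}$. Its principal
part at $p$ is $\phi(p)/z$.

Let $\psi$ be a nonzero holomorphic section of an exterior power of $\End V$ that is killed
by the operator $\Phi$ induced by $\phi$. By \eqref{eq:hitchin} and the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:subharmonic}
 \partial_z\partial_{\bar z}\log|\psi|^2
 \ge\frac{|\Phi^*\psi|^2-|\Phi\psi|^2}{|\psi|^2}\ge0
\end{equation}
away from its zeros, so $\log|\psi|$ is subharmonic. In particular $|\psi_p|^2$ is
subharmonic near $x_0$. There $\psi_p=\xi$, so \eqref{eq:hardy} and the mean value
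inequality give $|\psi_p|=O(\tau)$. Thus $\log|\psi_p|\le o(\tau)$, and the maximum
principle shows that $|\psi_p|$ is bounded near $x_0$.

\smallskip\noindent
\emph{Step 2: a divisor of small degree.}
Choose $p_1,\dots,p_e$ so that $\psi_{p_1},\dots,\psi_{p_e}$ form a basis of the span of all
the $\psi_p$ over the field of meromorphic functions on $X$. Then $1\le e\le r^2$. Put
\[
 u:=\log|\psi_{p_1}\wedge\dots\wedge\psi_{p_e}| .
\]
By Step~1, $u$ is subharmonic away from the $p_j$ and extends subharmonically across $x_0$.
The poles at the $p_j$ are at most simple. Hence on $\overline X$
\[
 \frac1{2\pi}\Delta u=\lambda-\sum_{j=1}^e\delta_{p_j}
\]
for a positive measure $\lambda$, whose total mass must be $e$. The effective divisor
$Z:=\sum_x\lfloor\lambda(\{x\})\rfloor\,x$ has degree at most $e<h$. So there is a nonzero
holomorphic one-form $\omega$ on $\overline X$ whose divisor is at least $Z$.

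\smallskip\noindent
\emph{Step 3: the residue theorem.}
Choose $q\in X\setminus\{p_1,\dots,p_e\}$ with $\omega(q)\ne0$ and $\phi(q)\ne0$. Write
$\psi_q=\sum_jF_j\psi_{p_j}$, with $F_j$ meromorphic on $X$. If $F_j\ne0$, then
$\log|F_j|=u_j-u$, where $u_j$ is defined like $u$ with $q$ in place of $p_j$. Therefore
\[
 \frac1{2\pi}\Delta\log|F_j|=\lambda_j-\lambda+\delta_{p_j}-\delta_q
\]
on $\overline X$, for a finite positive measure $\lambda_j$. It follows that $F_j$ has
finitely many zeros and poles. Near $x_0$ the Laplacian of $\log|F_j|$ is then a point mass,
so $F_j$ is meromorphic at $x_0$ too. Since orders are integers, the divisor of $F_j$ is at
least $-Z-q$.

Thus $F_j\omega$ has at most a simple pole at $q$ and no other pole. By the residue theorem
it is holomorphic, so $F_j$ is regular at $q$. Hence $\psi_q$ is regular at $q$, which
contradicts $\phi(q)\ne0$.
\end{proof}

\section{Bounded traces along simple closed curves}\label{sec:bounded}

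Let $\Mod(W)$ be the mapping class group of $W$ relative to the boundary. It acts on
$\pi_1(W)$ by automorphisms fixing $\kappa$, and it surjects onto the mapping class group of
the once-punctured surface.

\begin{proposition}\label{prop:orbit}
Let $h>r^2$ and $h\ge3$. Let $\sigma\colon\pi_1(W)\to\GL_r(\C)$ be semisimple, and suppose
that $\{\sigma\circ f:f\in\Mod(W)\}$ has compact closure $\mathcal K$ in
$\Hom(\pi_1(W),\GL_r(\C))$. Then $\sigma$ is unitary.
\end{proposition}

\begin{proof}
We may assume that $\sigma$ is irreducible. The Dehn twist about the boundary acts by
conjugation by $\kappa$. So the conjugates of each generator by the powers of
$\sigma(\kappa)$ are bounded. The generators generate the full matrix algebra, and hence the
powers of $\sigma(\kappa)$ are bounded in $\mathrm{PGL}_r(\C)$. Since
$\det\sigma(\kappa)=1$, the representation $\sigma$ is admissible. All elements of
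$\mathcal K$ take the same value on $\kappa$. By Lemma~\ref{lem:energy} we can therefore
define
\[
 U(X):=\max_{\sigma'\in\mathcal K}E(X,\sigma').
\]
This function is invariant under the mapping class group. It is continuous by
\eqref{eq:lipschitz}, and plurisubharmonic by Corollary~\ref{cor:psh}.

We claim that $U$ is constant. Forgetting the puncture gives a holomorphic submersion from
$\mathcal T$ to the Teichm\"uller space of closed surfaces of genus $h$. Its fibers are disks
on which the point-pushing subgroup acts cocompactly. By the maximum principle, $U$ is
constant on the fibers. It thus descends to an invariant plurisubharmonic function on the
base. For $h\ge3$ the boundary of $\mathcal M_h$ in its Satake compactification has
codimension at least two, so any two points of $\mathcal M_h$ lie on a connected complete
curve \cite[Chapter~2]{HM}. The maximum principle on these curves proves the claim.

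Fix $X$, and choose $\sigma'\in\mathcal K$ with $E(X,\sigma')=U(X)$. Since $U$ is constant,
$E(\,\cdot\,,\sigma')$ has a global maximum at $X$. Proposition~\ref{prop:nomax} gives $U=0$.
In particular $E(X,\sigma)=0$. The harmonic metric of $\sigma$ then has $\Psi=0$, so it is
flat.
\end{proof}

If $\rho$ is semisimple, then so is the algebra $A$, and the form $(x,y)\mapsto\tr(xy)$ is
nondegenerate on $A$. For a spanning marking there is thus a constant $c$ such that
\begin{equation}\label{eq:comparison}
 |x|\le c\max_{u\in\mathcal P_1}\bigl|\tr(\rho(u)x)\bigr|\qquad(x\in A).
\end{equation}
This inequality is analogous to the upper bound by filling lengths in \cite{KWZ}.

\begin{lemma}\label{lem:subsurface}
Under the hypotheses of Theorem~\ref{thm:unitary}, and for every spanning marking, the
restriction of $\rho$ to $\langle T_{k+1},\dots,T_g\rangle$ is unitary.
\end{lemma}

\begin{proof}
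This subgroup is $\pi_1(W)$ for a subsurface $W$ with one boundary component and genus
$h=g-k\ge4r^2$. It contains $\mathcal P_2$, so it generates $A$, and the restriction is
semisimple.

Let $f\in\Mod(W)$, extended by the identity. It takes the marking to a marking with the same
first block. For $j>k$, $y\in\{\beta_j,b_j^{-1}\}$ and $u\in\mathcal P_1$, the element
$uf(y)$ is therefore a nonseparating simple closed curve by Lemma~\ref{lem:simple}. By
\eqref{eq:comparison}, the matrices $\rho(f(\beta_j))$ and $\rho(f(b_j^{-1}))$ are bounded
independently of $f$. Their determinants have product one, so they stay in a compact subset
of $\GL_r(\C)$. The same holds for $\rho(f(\beta_j'))$, because (M1) is induced by an element
of $\Mod(W)$. By \eqref{eq:betagen}, the orbit of the restriction has compact closure.
Proposition~\ref{prop:orbit} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
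Take a spanning marking from Proposition~\ref{prop:span}. By Lemma~\ref{lem:subsurface}, the
handles $T_{k+1},\dots,T_g$ preserve a positive definite Hermitian form $Q$.

Consider another spanning marking with the same third block. Its last $g-k$ handles preserve
some positive definite form $Q'=Q(S\,\cdot\,,\cdot)$. The third block preserves both $Q$ and
$Q'$, so it commutes with $S$. Since it generates $A$, the operator $S$ commutes with all of
$\rho(\Gamma)$. Hence the last $g-k$ handles of the new marking preserve $Q$ as well.

We apply this observation to two kinds of markings. First, transport the second block to the
left of the first. This conjugates the second block by a single element of $\Gamma$, so the
marking remains spanning. It follows that $T_1,\dots,T_k$ preserve $Q$. Second, apply (M3) to
the original marking with $i=g$ and $z=c_1\cdots c_l$. The three blocks are unchanged, since
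$g>3k$. Thus $a_gz^{-1}b_g$ preserves $Q$, and so does $z$. As $l$ is arbitrary, every
generator of $\Gamma$ preserves $Q$.
\end{proof}

\section{Finite monodromy and the $p$-curvature conjecture}\label{sec:finite}

\subsection{Finitely many traces}

We use the following theorem.

\begin{theorem}[Landesman--Litt {\cite[Theorem~1.2.1]{LL}}]\label{thm:LL}
Let $\rho\colon\pi_1(\Sigma_{g,n})\to\GL_r(\C)$ be a representation whose conjugacy class has
finite orbit under the mapping class group. If $r<\sqrt{g+1}$, then $\rho$ has finite image.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Theorem~\ref{thm:LL}, it suffices to show that the tuples $\rho(\mathbf m)$, as
$\mathbf m$ ranges over all markings, fall into finitely many conjugacy classes. By
Proposition~\ref{prop:span}, every marking is obtained from a spanning one by one of finitely
many substitutions. So it is enough to consider spanning markings.

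Regard the elements of $\mathcal P_j$ as words in the marking. For each spanning marking
$\mathbf m$, choose subsets $\mathcal B_j\subset\mathcal P_j$ whose images are bases of $A$.
Record these subsets. For all $u\in\mathcal B_1$, $v\in\mathcal B_2$ and $w\in\mathcal B_3$,
record also the traces of
\begin{enumerate}
\item $uv$, $uw$, $vw$ and $uvw$;
\item $uy$, where $y$ is one of the $c_j$, or $y\in\{\beta_j,\beta_j'\}$ with $j>k$;
\item $yv$, where $y\in\{\beta_j,\beta_j'\}$ with $j\le k$.
\end{enumerate}
All these words are nonseparating simple closed curves, by Lemma~\ref{lem:simple} applied to
$\mathbf m$ or to its image under one move (M1). Their traces lie in the finite set
$\Theta(\rho)$, so only finitely many records occur.

Suppose that $\mathbf m$ and $\mathbf m'$ have the same record. Let $L_j$ be the linear
automorphism of $A$ that takes the basis $\rho(\mathcal B_j(\mathbf m))$ to the basis
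$\rho(\mathcal B_j(\mathbf m'))$. By (1),
\[
 \tr\bigl(L_i(x)L_j(y)\bigr)=\tr(xy)\qquad(i\ne j,\ x,y\in A).
\]
Nondegeneracy of the trace form gives $L_1=L_2=L_3=:L$. The triple products in (1) now give
\[
 \tr\bigl(L(x)L(y)L(z)\bigr)=\tr(xyz)=\tr\bigl(L(xy)L(z)\bigr)\qquad(x,y,z\in A).
\]
So $L$ is an algebra automorphism. In particular $L(1)=1$, and $L$ preserves traces. By (2)
and (3), $L$ takes $\rho(y(\mathbf m))$ to $\rho(y(\mathbf m'))$ for each of the words $y$
listed there. These words generate $\Gamma$ by \eqref{eq:betagen}. Hence $\rho(\mathbf m)$ and
$\rho(\mathbf m')$ define semisimple representations with the same character, and they are
conjugate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:burnside}]
The image of $\rho$ has entries in a finitely generated field. Only finitely many roots of
unity have degree at most $r$ over such a field, so $\Theta(\rho)$ is finite. By
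Theorem~\ref{thm:finite}, the semisimplification has finite image $G$.

Now assume $g\ge(r+1)J^2$, where $J=J(r)$. Let $N\subset\Gamma$ be the preimage of an abelian
normal subgroup of $G$ of index at most $J$. We use the pigeonhole argument of \cite{DT}. In a
subsurface of genus $J$ with one boundary component, two of the products
$\beta_1\cdots\beta_j$, $0\le j\le J$, agree modulo $N$. So some nonseparating simple closed
curve $\beta_{i+1}\cdots\beta_j$ lies in $N$. Doing this in $J$ disjoint subsurfaces, we
obtain a subsurface of genus $J$ whose curves $a_1,\dots,a_J$ all lie in $N$. A second
application gives a curve $\beta_{i+1}\cdots\beta_j\in N$ that meets $a_j$ once. Thus $J^2$
handles contain a one-holed torus whose fundamental group lies in $N$.

Consequently $\Sigma$ contains a subsurface of genus $r+1$ with one boundary component whose
fundamental group lies in $N$. On this subsurface the semisimplification is a sum of $r$
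characters of finite order. Each is given by intersection with an integral homology class,
modulo an integer. After a symplectic change of basis, these $r$ classes lie in the span of
the first $r$ handles. The last handle $(a,b)$ then maps trivially to $G$. The matrices
$\rho(a)$ and $\rho(b)$ are unipotent and have finite order, so both equal the identity.

Cut $\Sigma$ along $b$, and fill in the two holes with disks. The representation extends over
the disks and keeps the same image. Every homotopy class of paths between the centers of the
disks contains a simple arc, as one sees by pushing an endpoint. Closing up such arcs through
the handle, we find that every element of $\rho(\Gamma)$ is conjugate to the image of a simple
closed curve meeting $b$ once. So $\rho(\Gamma)$ is a finitely generated linear torsion group.
It is finite by Schur's theorem \cite[\S36]{CR}.
\end{proof}

\subsection{Connections on generic curves}

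Vanishing of the $p$-curvatures for almost all $p$ refers, as usual, to a model over a finitely
generated $\mathbb Z$-algebra. It is inherited by pullbacks, by subquotients, and by
specializations in a dense open subset of the base. We use three known facts about a
connection with this property on a smooth curve.
\begin{enumerate}
\item[(F1)] It has regular singularities \cite{Katz70}.
\item[(F2)] If the curve is generic, then every simple closed curve has monodromy of finite
order \cite{Shankar}.
\item[(F3)] If the curve and the connection are defined over a number field and the monodromy
is solvable, then the monodromy is finite \cite{Bost}; see also \cite{CC,Andre}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:pcurv}]
By (F2) and Corollary~\ref{cor:burnside}, the semisimplified monodromy is finite. So the
monodromy becomes unipotent on a finite \'etale cover $Y'\to Y$. By (F1), after enlarging $K$,
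the pullback $V'$ of the connection is an iterated extension of trivial connections. We show by
induction on the rank that such a connection is trivial when almost all its $p$-curvatures
vanish.

By induction, $V'$ is an extension of $(\mathcal O,d)$ by a trivial connection. If it does not
split, it has a quotient of rank two given by a nonzero class in $H^1_{\mathrm{dR}}(Y'/K)$.
Spread out over a variety over $\mathbb Q$ with function field $K$. Over a dense open subset,
relative de Rham cohomology is locally free and commutes with base change. So the class remains
nonzero at some closed point at which the vanishing of the $p$-curvatures persists. The
specialized connection is defined over a number field and has unipotent monodromy. By (F3) this
monodromy is trivial, and by (F1) the connection is trivial. This contradicts the nonvanishing
of its class.

Hence $V'$ is trivial, and $(V,\nabla)$ has finite monodromy.
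\end{proof}

\end{document}
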